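\documentclass[12pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\fraks}{\mathfrak{s}}
\newcommand{\pbar}{\overline{\mathfrak{p}}}
\newcommand{\td}{\,\mathrm{d}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

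\title{Restriction of unitary representations of rank one groups to discrete subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simple linear Lie group of real rank one, such as $SO_0(1,n+1)$, and let $\Gamma$ be any Zariski dense discrete subgroup, with critical exponent $\delta$. We decompose the restriction to $\Gamma$ of every irreducible unitary representation $\pi$ of $G$ whose decay exponent $\lambda$ satisfies $2\lambda\neq\delta$. For $\delta<2\lambda$ the restriction is contained in a multiple of the regular representation. For $\delta>2\lambda$ it is the sum of such a representation and exactly one irreducible representation $\pi_\Gamma$, which lives on the conical limit set. As a representation of the abstract group $\Gamma$, this summand determines both $\pi$ and the embedding of $\Gamma$. For non-tempered representations of rank one groups this extends the theorems of Cowling--Steger and Bishop--Steger from lattices to subgroups of infinite covolume, with no finiteness assumption. The main tool is a Hardy inequality for matrix coefficients.

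\medskip\noindent\emph{2020 MSC:} Primary 22E46; Secondary 22E40, 22D10.

\medskip\noindent\emph{Key words and phrases:} unitary representation, complementary series, branching law, discrete subgroup, critical exponent, limit set, Hardy inequality, rigidity.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The restriction of a complementary series representation has been studied for two very different kinds of subgroups. The first kind are reductive subgroups. M\"ollers and Oshima \cite{MO} decomposed the spherical complementary series $\pi_\sigma$, $0<\sigma<n$, of $O(1,n+1)$ under $O(1,m+1)\times O(n-m)$. They found a tempered continuous part and finitely many discrete components, the latter being present exactly when $\sigma>n-m$. The second kind are lattices. Cowling and Steger \cite{CS} proved that an irreducible unitary representation of a simple Lie group which is not square integrable stays irreducible on every lattice. Bishop and Steger \cite{BS} showed for $PSL(2,\RR)$ that this restriction even remembers how the lattice is embedded.

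Most discrete subgroups belong to neither class. They are Zariski dense, they have infinite covolume, and their limit sets are often fractal. They are not of type~I, so general theory does not even promise a canonical decomposition into irreducibles. We show that in real rank one there is nevertheless a simple branching law.

\medskip

Let $G$ be a connected simple linear Lie group of real rank one, acting on its symmetric space $X$ with base point $o$. Write $|g|=d(o,go)$ and let $2\rho$ be the exponential volume growth rate of $X$. The critical exponent of a discrete subgroup $\Gamma$ is
\[
\delta=\limsup_{R\to\infty}R^{-1}\log\#\{\gamma\in\Gamma:|\gamma|\leq R\}\leq2\rho.
\]
The $K$-finite matrix coefficients of an irreducible unitary representation $\pi$ decay like $e^{-\lambda|g|}$, up to a polynomial factor, for a number $\lambda=\lambda(\pi)$. The representation is tempered if and only if $\lambda\geq\rho$. For $G=SO_0(1,n+1)$ we have $2\rho=n$ and $2\lambda(\pi_\sigma)=n-\sigma$. We call a unitary representation of $\Gamma$ \emph{subregular} if it is contained in $\infty\cdot\ell^2(\Gamma)$, the countable multiple of the regular representation.

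\begin{thm*}[see Theorem~\ref{thm:main}]
Let $\Gamma\subseteq G$ be discrete and Zariski dense, and let $\pi$ be an irreducible unitary representation of $G$. If $\delta<2\lambda$, then $\pi|_\Gamma$ is subregular. If $\delta>2\lambda$, then
\[
\pi|_\Gamma=\pi_\Gamma\oplus\pi_\reg,
\]
where $\pi_\Gamma$ is irreducible and not tempered, and $\pi_\reg$ is subregular. Inequivalent representations $\pi$ have inequivalent summands $\pi_\Gamma$.
\end{thm*}

The group $\Gamma$ need not be geometrically finite or finitely generated. The summand $\pi_\reg$ consists of the vectors whose boundary values vanish on the conical limit set (Proposition~\ref{prop:conical}). It is zero if that set has full measure. If $\pi$ is a complementary series representation and $\Gamma$ acts faithfully with a non-empty domain of discontinuity, then $\pi_\reg$ is all of $\infty\cdot\ell^2(\Gamma)$ (Proposition~\ref{prop:infinite}). Thus for Zariski dense $\Gamma\subseteq SO_0(1,n+1)$ with limit set different from $S^n$,
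\[
\pi_\sigma|_\Gamma\cong
\begin{cases}
\infty\cdot\ell^2(\Gamma)&\text{if }\sigma<n-\delta,\\
\infty\cdot\ell^2(\Gamma)\oplus(\pi_\sigma)_\Gamma&\text{if }\sigma>n-\delta.
\end{cases}
\]
The threshold is that of \cite{MO}, with $\delta$ in place of $m$. However, their series of discrete components has collapsed to a single one. The reason is that a function on a Zariski dense limit set determines its own derivatives. In Section~\ref{sec:nondense} we combine the two theorems to treat subgroups which are not Zariski dense, and there the whole series reappears.

\begin{thm*}[see Theorem~\ref{thm:rigid}]
For groups with trivial center and non-trivial $\pi$, the representation $\pi_\Gamma$ of the abstract group $\Gamma$ determines the triple $(G,\,\Gamma\hookrightarrow G,\,\pi)$ up to isomorphism.
\end{thm*}

Two questions are left open. At the critical value $\delta=2\lambda$ the restriction is tempered, but we do not decompose it. Also, outside the two situations just described we do not compute the multiplicity of the regular representation in $\pi_\reg$.

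The proof treats all non-tempered representations at once and does not use the classification of the unitary dual. In the non-compact picture, the matrix coefficients of an arbitrary Hilbert space vector satisfy a finite system of differential equations up to a square integrable error. This gives boundary values on sets of dimension greater than $2\lambda$, and a Hardy inequality for vectors whose boundary values vanish (Section~\ref{sec:Hardy}). Averaging over a free subsemigroup of $\Gamma$ (Section~\ref{sec:semigroup}) shows that an intertwining operator acts pointwise on boundary values. Zariski density then forces it to act by a scalar (Section~\ref{sec:decomp}).

\medskip

Besides \cite{MO,CS,BS}, the following work is closest to ours.
\begin{itemize}
\item Discrete components for reductive subgroups were obtained by restricting functions to submanifolds of the boundary, see Neretin \cite{Ner}, Speh--Venkataramana \cite{SV} and Speh--Zhang \cite{SZ}. Weiske \cite{Wei} found the full branching law to $O(1,n)$ for the representations on differential forms.
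\item The relation between $\delta$ and the summability of matrix coefficients on $\Gamma$ was exploited by Shalom \cite{Sha}. The case $\delta<2\lambda$ of the theorem is a standard consequence of it.
\item Proving irreducibility through limits of averages over large spheres in $\Gamma$ is the method of Bader--Muchnik \cite{BM}. Boucher \cite{Bou} and Boyer--Picaud \cite{BP} constructed and studied analogues of the complementary series on the boundary of a hyperbolic group. For spherical $\pi$ and convex cocompact $\Gamma$, our $\pi_\Gamma$ is a representation of that kind.
\item Our Hardy inequality is modelled on the one for uniformly fat sets \cite{Lew} and on the use of polynomial inequalities in trace theory \cite{JW}. The semigroups follow the construction of Bishop--Jones \cite{BJ}.
\end{itemize}

\paragraph{Notation.} $\NN=\{0,1,2,\ldots\}$. Inner products are linear in the first variable. The letter $C$ denotes constants which may change from line to line.

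\section{Boundary values of non-tempered representations}

The material in this section is essentially known. We arrange it in the form needed later.

\subsection{Subgroups and decompositions}

For use in Section~\ref{sec:nondense} we allow a compact factor. So let $G=G_1\times U$, where $G_1$ is connected, simple, linear and of real rank one, and $U$ is a compact Lie group. Let $K$ be a maximal compact subgroup and $X=G/K$, with the metric scaled so that the largest sectional curvature is $-1$. The Gromov product
\[
(x|y)=\tfrac12\big(d(o,x)+d(o,y)-d(x,y)\big)
\]
extends continuously to $\overline X=X\cup\partial X$. It is infinite only for $x=y\in\partial X$.

Let $A=\{a_t=\exp(tH)\}\subseteq G_1$ be such that $a_to$ is a unit speed geodesic, with end points $x_\pm$ as $t\to\pm\infty$. The stabilizers of $x_-$ and $x_+$ are $MAN$ and $\overline P=MA\overline N$, with $M\subseteq K$. On $\frakn$ the operator $\Ad(a_t)$ has eigenvalues among $e^{-t},e^{-2t}$ and determinant $e^{-2\rho t}$. Choose $w_0\in K\cap G_1$ with $w_0a_tw_0^{-1}=a_{-t}$. The group $S=NA$ acts simply transitively on $X$, and its left Haar measure is $\mathrm ds=e^{2\rho t}\td n\td t$ for $s=na_t$.

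We identify $N$ with $\partial X\setminus\{x_-\}$ by $n\mapsto nx_+$. Fix a left invariant metric $|n^{-1}n'|_N$ on $N$ with $|a_tna_{-t}|_N=e^{-t}|n|_N$. For $n,n'$ in a fixed ball and $t,t'\in[0,\infty]$ we have
\begin{equation}\label{eq:Gromov}
(na_to\,|\,n'a_{t'}o)=\min\big(t,\,t',\,-\log|n^{-1}n'|_N\big)+O(1).
\end{equation}

A finite measure $\mu$ on $\overline X$ is called \emph{$d$-Frostman} if
\[
\mu\{y:(x|y)\geq j\}\leq Ce^{-dj}\qquad\text{for all }x\in\overline X,\ j\geq0.
\]
A measure on $G$ is $d$-Frostman if its image under $g\mapsto go$ is. The property passes to translates, and to weak limits if the constant is uniform. The $K$-invariant measure on $\partial X$ is $2\rho$-Frostman, and no non-zero measure on $\partial X$ is $d$-Frostman with $d>2\rho$.

A subgroup $\Gamma\subseteq G$ is called \emph{Zariski dense} if its projection to $G_1$ is Zariski dense over $\RR$ and its projection to $U$ is dense. Then no non-zero polynomial on $N$ vanishes on $g\Gamma x\cap N$, for any $g\in G$ and $x\in\partial X$.

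\subsection{The Jacquet module}

Let $(\pi,\calH)$ be an irreducible unitary representation of $G$. Denote by $V\subseteq\calH^\infty$ the spaces of $K$-finite and of smooth vectors. The spaces $V/\frakn^kV$ are finite-dimensional. The eigenvalues of $-H$ on $V/\frakn V$ are the \emph{exponents} of $\pi$, and $\lambda$ is their smallest real part. We use the following consequences of the work of Casselman and Langlands, see \cite[Chapter VIII]{Kna} and \cite{HS}.

\begin{fact}\label{fact}
\begin{enumerate}
\item[(i)] For $v,w\in V$ we have $|\ip{\pi(g)v}{w}|\leq C(1+|g|)^re^{-\lambda|g|}$ for some $r$, and this fails if $\lambda$ is replaced by a larger number. The representation $\pi$ is tempered if and only if $\lambda\geq\rho$.
\item[(ii)] Let $\lambda<\rho$. Then $\lambda$ is an exponent, and all other exponents have real part greater than $\rho$. The generalized eigenspace $J_0$ for $\lambda$ is an eigenspace and carries an irreducible representation $\xi$ of $M$. The pair $(\xi,\lambda)$ determines $\pi$.
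\end{enumerate}
\end{fact}

Let us recall why (ii) holds. By Frobenius reciprocity, an irreducible $MA$-quotient of $V/\frakn V$ with exponent $\mu$ embeds $V$ into a principal series representation. If $\Real\mu=\rho$, this representation is unitarily induced and $\pi$ is tempered. If $\Real\mu<\rho$, it is dual to a standard module. Its parameter and the embedding are then unique by the Langlands classification, and $\mu$ is real because $\pi$ is unitary. Finally, the Casimir element gives $(H+\lambda)(H+2\rho-\lambda)=0$ on $J_0$, which excludes Jordan blocks.

Unless stated otherwise, we assume from now on that $\lambda<\rho$. Fix an integer $k_0>2\rho$. Let $V_+\subseteq V$ be the preimage of the sum of those generalized eigenspaces of $-H$ in $V/\frakn^{k_0}V$ whose eigenvalues have real part greater than $\rho$. It is stable under $M$ and under the Lie algebra $\fraks$ of $S$. Put
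\[
J=V/V_+.
\]
This is a finite-dimensional representation $\varpi$ of $S$. By Fact~\ref{fact} we have $J/\frakn J=J_0$, while the eigenvalues of $-H$ on $\frakn J$ lie in $\lambda+1+\NN$. So $J_0$ is the $\lambda$-eigenspace in $J$, and
\begin{equation}\label{eq:generated}
J=\calU(\frakn)J_0.
\end{equation}
In particular, $e^{\lambda t}\varpi(a_t)$ converges to the projection onto $J_0$ as $t\to\infty$. Let $\pr_0:V\to J_0$ be the resulting map. We fix an $M$-invariant inner product on $J_0$ and a linear section $J\to V$, $w\mapsto\widetilde w$.

For $u\in\calH$ define $\Phi_u:S\to J^*$ by $\Phi_u(s)(w)=\ip{\pi(s)\widetilde w}{u}$. For $Y\in\fraks$,
\begin{equation}\label{eq:ODE}
\tfrac{\mathrm d}{\mathrm dt}\big|_{t=0}\Phi_u(s\exp tY)(w)=\Phi_u(s)(\varpi(Y)w)+\ip{\pi(s)v_{Y,w}}{u},
\end{equation}
where $v_{Y,w}=Y\widetilde w-(\varpi(Y)w)^\sim$ belongs to $V_+$. Writing $R_u(s)(w)=\ip{\pi(s)v_{H,w}}{u}$ and integrating, we obtain
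\begin{equation}\label{eq:Duhamel}
\Phi_u(sa_t)=\Phi_u(s)\circ\varpi(a_t)+\int_0^tR_u(sa_\tau)\circ\varpi(a_{t-\tau})\td\tau.
\end{equation}

\subsection{The boundary value map}

Let $\calV\to\partial X=G/\overline P$ be the bundle whose sections are the functions $f:G\to J_0$ with $f(gma_t\overline n)=e^{-\lambda t}\xi(m)^{-1}f(g)$. We give it the $K$-invariant Hermitian metric.

\begin{lem}\label{lem:beta}
There is a continuous $G$-map $\beta:\calH^\infty\to C^\infty(\partial X,\calV)$ with
\[
\lim_{t\to\infty}e^{\lambda t}\ip{\pi(ga_t)v}{u}=\ip{\pr_0v}{\beta(u)(g)},\qquad v\in V,\ u\in\calH^\infty,
\]
locally uniformly in $g$. For every $g$ the map $V\to J_0$, $u\mapsto\beta(u)(g)$, is onto. There is $\Theta\in GL(J_0)$ such that $\pr_0v=\Theta\beta(v)(w_0)$ for all $v\in V$.
\end{lem}

\begin{proof}
For $v\in\frakn^{k_0}V$ we move the derivatives to $u$ and find $\ip{\pi(a_t)v}{u}=O(e^{-k_0t})$ as $t\to\infty$. If $f'+\mu f=O(e^{-\rho t})$ with $\Real\mu>\rho$, then $f=O(e^{-\rho t})$. Hence $\ip{\pi(a_t)v}{u}=O(e^{-\rho t})$ for all $v\in V_+$, with a constant bounded by a continuous seminorm of $u$. By \eqref{eq:Duhamel} the limit
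\[
b(v,u)=\lim_{t\to\infty} e^{\lambda t}\ip{\pi(a_t)v}{u}
\]
exists for all $v\in V$, uniformly on bounded sets of $\calH^\infty$, and it depends on $v$ only through $\pr_0v$. We define $\beta$ by $\ip{\pr_0v}{\beta(u)(g)}=b(v,\pi(g)^{-1}u)$. Equivariance under $MA$ is clear. For $Y\in\overline\frakn$ we have
\[
\ip{\pi(a_t)v}{Yu}=-\ip{\pi(a_t)(\Ad(a_{-t})Y)v}{u}=O(e^{-(\lambda+1)t}),
\]
which gives invariance under $\overline N$.

If $b$ vanished on $V\times V$, then \eqref{eq:Duhamel} would give decay with an exponent larger than $\lambda$, contrary to Fact~\ref{fact}. So $\beta(V)(1)$ is a non-zero $M$-submodule of $J_0$, hence equal to $J_0$. Surjectivity at other points follows from $G=K\overline P$. Finally, for $u,v\in V$ we have $\overline{b(v,u)}=b(\pi(w_0)^{-1}u,\pi(w_0)^{-1}v)$. Therefore $\pr_0$ and $v\mapsto\beta(v)(w_0)$ have the same kernel, namely the left radical of $b$ on $V\times V$.
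\end{proof}

\section{Traces and a Hardy inequality}\label{sec:Hardy}

\subsection{A square function estimate}

\begin{lem}\label{lem:square}
For $v\in V_+$ there is $C$ such that $\int_S|\ip{\pi(s)v}{u}|^2\td s\leq C\|u\|^2$ for all $u\in\calH$.
\end{lem}

\begin{proof}
First let $v=Dv'$, where $v'\in V$ and $D$ is a product of $k_0$ root vectors in $\frakn$. Then $\Ad(a_t)D=e^{-jt}D$ with $j\geq k_0$. We claim that for $w\in V$,
\begin{equation}\label{eq:decay}
|\ip{\pi(na_t)v}{w}|\leq Ce^{-k_0t}(1+|n|_N)^{-k_0},\qquad n\in N,\ t\geq0.
\end{equation}
For $|n|_N\leq1$, write $\pi(na_t)v=e^{-jt}(\Ad(n)D)\pi(na_t)v'$ and move $\Ad(n)D$ to $w$.

For $|n|_N=e^\tau\geq1$, write $na_t=a_{-\tau}n'a_{\tau+t}$ with $|n'|_N=1$. Since $n'x_+\neq x_+$, we have $\frakg=\pbar+\Ad(n')\pbar$. By the Poincar\'e--Birkhoff--Witt theorem,
\[
\Ad(n')D=\sum_iD_i\cdot\Ad(n')D_i',\qquad D_i,D_i'\in\calU(\pbar).
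\]
The $D_i,D_i'$ have degree at most $k_0$, and by compactness they can be chosen bounded independently of $n'$. Then
\[
\pi(na_t)v=e^{-j(\tau+t)}\sum_i\big(\Ad(a_{-\tau})D_i\big)\,\pi(na_t)\,\big(\Ad(a_{-\tau-t})D_i'\big)v'.
\]
The operators $\Ad(a_{-\tau})$, $\tau\geq0$, are uniformly bounded on $\pbar$. This proves \eqref{eq:decay}.

Put $c(s)=\ip{\pi(s)v}{v}$. As $k_0>2\rho$, the function $c$ is integrable over $\{t\geq0\}$ for the left Haar measure and for the right Haar measure $\mathrm dn\td t$. Since $|c(s^{-1})|=|c(s)|$, we get $c\in L^1(S,\mathrm ds)$. By the Schur test the kernel $c(s^{-1}s')$ defines a bounded operator on $L^2(S)$. So $f\mapsto\int f(s)\pi(s)v\td s$ is bounded from $L^2(S)$ to $\calH$, and its adjoint gives the estimate for $v$.

Next suppose that the estimate holds for $(H+\mu)v$, where $\Real\mu>\rho$. The function $f(t)=\ip{\pi(na_t)v}{u}$ is bounded, so with $g=f'+\mu f$ we have $f(t)=\int_0^\infty e^{-\mu\tau}g(t-\tau)\td\tau$. By Young's inequality,
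\[
\|e^{\rho t}f\|_{L^2(\RR)}\leq(\Real\mu-\rho)^{-1}\|e^{\rho t}g\|_{L^2(\RR)}.
\]
Integrating over $n$ gives the estimate for $v$. The lemma follows by induction from the definition of $V_+$.
\end{proof}

For a compact set $\Omega\subseteq S$ and a finite-dimensional subspace $E\subseteq V_+$, put
\[
e_u(s)=\sup\{|\ip{\pi(ss')v}{u}|:s'\in\Omega,\ v\in E,\ \|v\|\leq1\}.
\]
We allow $\Omega$ and $E$ to be enlarged from line to line, always independently of $u$. Since $V_+$ is stable under $\fraks$, Lemma~\ref{lem:square} and the local Sobolev inequality on $S$ give
\begin{equation}\label{eq:error}
\int_Se_u(s)^2\td s\leq C\|u\|^2.
\end{equation}
We have $|R_u|\leq Ce_u$. Integrating \eqref{eq:ODE} also shows that, for $s'$ in a compact subset of $S$,
\begin{equation}\label{eq:almostflat}
|\Phi_u(ss')-\Phi_u(s)\circ\varpi(s')|\leq Ce_u(s).
\end{equation}

\subsection{Traces on Frostman measures}

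Let $B\subseteq N$ be a ball and let $B'$ be its $1$-neighbourhood. Put
\[
\varepsilon_u(\tau)^2=e^{2\rho\tau}\int_{B'}e_u(na_\tau)^2\td n,\qquad\tau\geq0.
\]
By \eqref{eq:error} we have $\int_0^\infty\varepsilon_u^2\td\tau\leq C\|u\|^2$. Suppose that a measure $\mu$ on $B$ gives mass at most $Ce^{-d\tau}$ to every ball of radius $e^{-\tau}$, for a given $\tau\geq0$. Then
\begin{equation}\label{eq:average}
\int_Be_u(na_\tau)^2\td\mu(n)\leq Ce^{-d\tau}\varepsilon_u(\tau)^2,
\end{equation}
with a larger $\Omega$ on the right. Indeed, $e_u(na_\tau)$ is bounded by the enlarged $e_u(n'a_\tau)$ whenever $|n^{-1}n'|_N\leq e^{-\tau}$. Average over these $n'$ and apply Fubini's theorem.

\begin{prop}\label{prop:trace}
\begin{enumerate}
\item[(i)] Let $p$ be a $d$-Frostman probability measure on $G$, and let $0\leq\kappa\leq\lambda$ with $2\kappa<d$. For $v\in V$,
\[
\int_Ge^{2\kappa|g|}|\ip{\pi(g)v}{u}|^2\td p(g)\leq C\|u\|^2,\qquad u\in\calH.
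\]
\item[(ii)] Let $\nu$ be a $d$-Frostman measure on $\partial X$ with $\eta=d/2-\lambda>0$. Then $\beta$ extends to a bounded operator $\beta_\nu:\calH\to L^2(\nu,\calV)$. For $\nu$-almost every $n\in N$, the functional $\ip{\,\cdot\,}{\beta_\nu(u)(n)}$ on $J_0$ is the limit of $e^{\lambda t}\Phi_u(na_t)|_{J_0}$. Moreover,
\begin{equation}\label{eq:trace}
\int_B\big|\ip{\,\cdot\,}{\beta_\nu(u)(n)}-\Phi_u(n)|_{J_0}\big|^2\td\nu(n)\leq C\int_0^\infty e^{-\eta\tau}\varepsilon_u(\tau)^2\td\tau.
\end{equation}
\end{enumerate}
The constants depend on $p$ and $\nu$ only through $d$ and the Frostman constant.
\end{prop}

\begin{proof}
(i) For large $B$, the space $X$ is covered by a bounded set, the half-cylinder $\{na_to:n\in B,\,t\geq0\}$, and its translate by $w_0$. So we may assume that $p$ is carried by elements $g=na_tk$ with $n\in B$, $t\geq0$ and $k\in K$. For these $|g|=t+O(1)$. The vectors $\pi(k)v$ form a bounded subset of a finite-dimensional space, which we may assume to lie in $\widetilde J+E$. By \eqref{eq:Duhamel} and $\|\varpi(a_t)\|\leq Ce^{-\lambda t}$,
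\[
e^{\kappa t}|\ip{\pi(g)v}{u}|\leq C\|u\|+C\int_0^te^{\kappa\tau}e_u(na_\tau)\td\tau.
\]
By \eqref{eq:Gromov}, the image in $B$ of the restriction of $p$ to $\{t\geq\tau\}$ satisfies the hypothesis of \eqref{eq:average}. Minkowski's inequality now bounds the $L^2(p)$-norm of the right hand side by
\[
C\|u\|+C\int_0^\infty e^{(\kappa-d/2)\tau}\varepsilon_u(\tau)\td\tau\leq C\|u\|.
\]

(ii) For smooth $u$ and $w\in J_0$, formula \eqref{eq:Duhamel} gives
\[
\ip{w}{\beta(u)(n)}=\Phi_u(n)(w)+\int_0^\infty e^{\lambda\tau}R_u(na_\tau)(w)\td\tau.
\]
For every $u\in\calH$, by \eqref{eq:average}, the function $\int_0^\infty e^{\lambda\tau}|R_u(na_\tau)|\td\tau$ has $L^2(B,\nu)$-norm at most $C\int_0^\infty e^{-\eta\tau}\varepsilon_u(\tau)\td\tau$. So the right hand side converges almost everywhere and is continuous in $u\in\calH$. The Cauchy--Schwarz inequality gives \eqref{eq:trace}. Since $B$ and $w_0B$ cover $\partial X$ for large $B$, all assertions follow.
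\end{proof}

By continuity, $\beta_{g\nu}(\pi(g)u)=g\cdot\beta_\nu(u)$ for all $g\in G$.

\subsection{The Hardy inequality}

Let $\Gamma\subseteq G$ be discrete and Zariski dense. Let $\nu\neq0$ be a $d$-Frostman measure on $\partial X$ with $d>2\lambda$, and consider the closed $\Gamma$-invariant subspace
\[
\calH_0(\nu)=\{u\in\calH:\beta_{\gamma\nu}(u)=0\text{ for all }\gamma\in\Gamma\}.
\]

\begin{thm}\label{thm:Hardy}
For every $v\in V$ there is $C$ such that
\[
\sum_{\gamma\in\Gamma}|\ip{\pi(\gamma)v}{u}|^2\leq C\|u\|^2,\qquad u\in\calH_0(\nu).
\]
Consequently $\calH_0(\nu)$ is subregular.
\end{thm}

\begin{proof}
Let $0\neq\varphi\in J^*$. By \eqref{eq:generated} the polynomial $n\mapsto(\varphi\circ\varpi(n))|_{J_0}$ is non-zero. Hence, for any $k\in K$, it does not vanish identically on $k\Gamma\supp\nu\cap N$. The pairs $(k,\varphi)$ with $|\varphi|=1$ form a compact set. So there are a finite set $F\subseteq\Gamma$ and a ball $B$ such that the measures $\nu_k=\sum_{h\in F}kh\nu$ satisfy
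\[
|\varphi|^2\leq C\int_B\big|(\varphi\circ\varpi(n))|_{J_0}\big|^2\td\nu_k(n),\qquad k\in K,\ \varphi\in J^*.
\]
The $\nu_k$ are uniformly $d$-Frostman. Suppose that $\beta_{\nu_k}(u)=0$ for some $k$. Take $\varphi=\Phi_u(1)$ and apply \eqref{eq:almostflat} and \eqref{eq:trace}. This gives the local inequality
\begin{equation}\label{eq:Poincare}
|\Phi_u(1)|^2+e_u(1)^2\leq C\int_0^\infty\!\!\int_{B'}e^{-\eta t}e_u(na_t)^2\,e^{2\rho t}\td n\td t.
\end{equation}

Now let $u\in\calH_0(\nu)$, and write $\gamma=s_\gamma k_\gamma$ with $s_\gamma\in S$ and $k_\gamma\in K$. The vector $\pi(s_\gamma)^{-1}u=\pi(k_\gamma)\pi(\gamma)^{-1}u$ has zero trace on $\nu_{k_\gamma}$. Applying \eqref{eq:Poincare} to it yields
\[
|\Phi_u(s_\gamma)|^2+e_u(s_\gamma)^2\leq C\sum_{j\in\NN}e^{-\eta j}\int_{Z_{\gamma,j}}e_u(s)^2\td s,
\]
where $Z_{\gamma,j}=s_\gamma\{na_t:n\in B',\ j\leq t\leq j+1\}$. If $s\in Z_{\gamma,j}$, then $\gamma o$ lies within a fixed distance of $sa_{-j}o$. As $\Gamma$ is discrete, the number of such $\gamma$ is bounded independently of $s$ and $j$. Summing over $\gamma$ and using \eqref{eq:error}, we obtain
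\begin{equation}\label{eq:Hardy}
\sum_{\gamma\in\Gamma}\big(|\Phi_u(s_\gamma)|^2+e_u(s_\gamma)^2\big)\leq C\|u\|^2.
\end{equation}
This implies the stated inequality, because the vectors $\pi(k_\gamma)v$ are bounded in $\widetilde J+E$.

Finally, let $(v_i)$ be a basis of $V$, scaled so that the corresponding constants are summable. Then $u\mapsto(\ip{u}{\pi(\gamma)v_i})_{\gamma,i}$ is a bounded injective $\Gamma$-map from $\calH_0(\nu)$ to $\infty\cdot\ell^2(\Gamma)$. Its polar decomposition provides an isometric one.
\end{proof}

\section{Frostman measures on a discrete group}\label{sec:semigroup}

We need measures on $\Gamma$ which are Frostman together with their images under inversion. For a measure $p$ on $\Gamma$ we write $\check p(\gamma)=p(\gamma^{-1})$. In view of Section~\ref{sec:rigid}, suppose that $\Gamma$ is discrete and Zariski dense in two groups $G$ and $G'$, and mark the objects for $G'$ by a prime. A finite set $\calA\subseteq\Gamma$ has \emph{type $(R,R')$} if the integer parts of $|\gamma|$ and $|\gamma|'$ equal $R$ and $R'$ for all $\gamma\in\calA$.

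\begin{lem}\label{lem:semigroup}
There are constants $c,c_0$ and a finite set $F\subseteq\Gamma$ with the following properties.
\begin{enumerate}
\item[(i)] For $\gamma,h\in\Gamma$ there is $f\in F$ such that $|\gamma fh|$ differs from $|\gamma|+|h|$ by at most $c$, and the same holds for $|\cdot|'$.
\item[(ii)] Let $\calA$ have type $(R,R')$ and at least $c_0$ elements. Then $R,R'\geq2c$, and there is a set $\Sigma\subseteq\Gamma$ with $\log\#\Sigma\geq\log\#\calA-c$ which freely generates a semigroup. Every $\gamma\in\Sigma^m$ satisfies $m(R-c)\leq|\gamma|\leq m(R+c)$. If $p_m$ is the uniform probability measure on $\Sigma^m$, then $p_m$ and $\check p_m$ are $d$-Frostman, uniformly in $m$, with
\[
d=\frac{\log\#\Sigma}{R+c}.
\]
The same holds in $G'$, with $R'$ in place of $R$.
\end{enumerate}
\end{lem}

\begin{proof}
Below, $O(1)$ is independent of $\calA$ and $m$. Stabilizers of boundary points have infinite index in $\Gamma$, and a group is not the union of two cosets of subgroups of infinite index. So for $x,y\in\overline X$ and $x',y'\in\overline{X'}$ there is $f\in\Gamma$ for which $(fx|y)$ and $(fx'|y')'$ are both finite. By compactness, $\overline X\times\overline X\times\overline{X'}\times\overline{X'}$ is covered by finitely many products of four open sets, on each of which both quantities are $O(1)$ for a single $f$. Let $F$ consist of these $f$. Taking $(x,y,x',y')=(ho,\gamma^{-1}o,ho',\gamma^{-1}o')$ proves (i).

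For (ii), note that a fixed proportion of the $\gamma\in\calA$ have $(\gamma o,\gamma^{-1}o,\gamma o',\gamma^{-1}o')$ in one member of the cover. Multiply them on the left by the corresponding $f$. Any two elements $\sigma,\tilde\sigma$ of the resulting set satisfy
\[
|\sigma|=R+O(1),\qquad(\sigma^{-1}o\,|\,\tilde\sigma o)=O(1),
\]
and likewise in $X'$. Fix a large $L$, depending only on these bounds. By discreteness we can pass to a subset $\Sigma$, again of fixed proportion, in which distinct elements satisfy $|\sigma^{-1}\tilde\sigma|\geq L$ and $|\sigma\tilde\sigma^{-1}|\geq L$ for both lengths. By taking $c_0$ large we make $R$ and $R'$ as large as we wish.

Let $\gamma=\sigma_1\cdots\sigma_m$ be a word in $\Sigma$, with prefixes $\gamma_i=\sigma_1\cdots\sigma_i$. The chain $(\gamma_io)$ has long steps and bounded Gromov products at its vertices. By the local-to-global principle in hyperbolic spaces \cite[Chapter 5]{GH}, each $\gamma_io$ lies within $O(1)$ of the segment $[o,\gamma o]$, and $|\gamma_i|=|\gamma_{i-1}|+R+O(1)$.

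Suppose that two words $\gamma,\tilde\gamma$ first differ in the $i$-th letter. Then $|\gamma_i|=|\tilde\gamma_i|+O(1)$ and $d(\gamma_io,\tilde\gamma_io)\geq L$. For large $L$ this forces
\[
(\gamma o|\tilde\gamma o)<|\gamma_i|\leq i(R+c).
\]
In particular, distinct words give distinct elements. The words with $(\gamma o|x)\geq j$ have mutual Gromov products at least $j-O(1)$. Hence they all share their first $\lfloor(j-O(1))/(R+c)\rfloor$ letters, and their $p_m$-measure is at most $Ce^{-dj}$. The same argument applies to $\Sigma^{-1}$ and to $X'$.
\end{proof}

Take $G'=G$ and $d_0<d_1<\delta$. There are sets of type $(R,R)$ with $\log\#\calA\geq d_1R$ for arbitrarily large $R$. So the lemma yields measures $p_m$ with $d>d_0$. Thus $d$ can be taken as close to $\delta$ as we like.

\section{Decomposition of representations}\label{sec:decomp}

\subsection{A limit formula}

Let $\Gamma$ be discrete and Zariski dense with $\delta>2\lambda$. Let $p_m$ be as in Lemma~\ref{lem:semigroup}, with $d>2\lambda$. Choose Cartan decompositions $\gamma=k_\gamma a_{|\gamma|}l_\gamma^{-1}$. After passing to a subsequence, the images of $p_m$ under $\gamma\mapsto(k_\gamma,l_\gamma)$ converge weakly to a probability measure $\omega$ on $K\times K$. Let $\nu$ and $\nu^-$ be the images of $\omega$ under $(k,l)\mapsto kx_+$ and $(k,l)\mapsto lw_0x_+$. They are the limit distributions of $\gamma o$ and $\gamma^{-1}o$, so both are $d$-Frostman. In particular they have no atoms.

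\begin{lem}\label{lem:limit}
Let $f\in C(K\times K)$ and $u,v\in\calH$, and assume that $u$ or $v$ is $K$-finite. Then
\begin{multline*}
\lim_m\sum_\gamma p_m(\gamma)f(k_\gamma,l_\gamma)e^{\lambda|\gamma|}\ip{\pi(\gamma)v}{u}\\
=\int f(k,l)\ip{\Theta\beta_{\nu^-}(v)(lw_0)}{\beta_\nu(u)(k)}\td\omega(k,l).
\end{multline*}
\end{lem}

\begin{proof}
For $u,v\in V$ this follows from Lemma~\ref{lem:beta}. For fixed $v\in V$, the sums are bounded by $C\|u\|$ uniformly in $m$, by Proposition~\ref{prop:trace}\,(i). The right hand side is continuous in $u$ by part (ii) of that proposition. So the formula extends to all $u\in\calH$. For fixed $u\in V$ we argue in the same way with $\check p_m$.
\end{proof}

\subsection{Intertwining operators}

Let $(\pi',\calH')$ be a second irreducible unitary representation of $G$, and assume that $d>2\lambda'$ as well.

\begin{prop}\label{prop:intertwiner}
Let $T:\calH\to\calH'$ be a bounded $\Gamma$-map.
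\begin{enumerate}
\item[(i)] If $\lambda<\lambda'$, then $T^*\calH'\subseteq\calH_0(\nu)$.
\item[(ii)] If $\lambda=\lambda'$ and $\pi\not\cong\pi'$, then $T\calH\subseteq\calH_0'(\nu)$.
\item[(iii)] If $\pi=\pi'$, then $(T-z)\calH\subseteq\calH_0(\nu)$ for some scalar $z$.
\end{enumerate}
\end{prop}

\begin{proof}
For $v\in V$ and $u'\in V'$ we have
\begin{equation}\label{eq:swap}
\ip{\pi(\gamma)v}{T^*u'}=\ip{\pi'(\gamma)Tv}{u'}.
\end{equation}
Each side contains a $K$-finite vector, so Lemma~\ref{lem:limit} applies to both. Multiply by $e^{\lambda|\gamma|}$ and average. If $\lambda<\lambda'$, the right hand side tends to zero. Hence
\[
\ip{\Theta\beta(v)(lw_0)}{\beta_\nu(T^*u')(k)}=0\qquad\text{for $\omega$-almost all }(k,l).
\]
The space $V$ has a countable basis and $\beta(V)(lw_0)=J_0$, so $\beta_\nu\circ T^*=0$. As $T^*\calH'$ is $\Gamma$-invariant, (i) follows. From now on let $\lambda=\lambda'$.

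\smallskip\emph{Step 1: $T$ acts pointwise on traces.} Now \eqref{eq:swap} gives, for $\omega$-almost all $(k,l)$ and all $v\in V$, $u'\in V'$,
\[
\ip{\Theta\beta(v)(lw_0)}{\beta_\nu(T^*u')(k)}=\ip{\Theta'\beta'_{\nu^-}(Tv)(lw_0)}{\beta'(u')(k)}.
\]
So for $\nu$-almost every $x$, the linear map $u'\mapsto\beta_\nu(T^*u')(x)$ on $V'$ factors through $u'\mapsto\beta'(u')(x)$. This defines a section $Q'$ of $\Hom(\calV',\calV)$ with
\[
\beta_\nu(T^*u')=Q'\beta'_\nu(u').
\]
The section $Q'$ lies in $L^2(\nu)$, because finitely many $\beta'(u')$ span all fibres of $\calV'$. The identity extends to all $u'\in\calH'$ by continuity. Exchanging the roles of $T$ and $T^*$, we find a section $Q$ of $\Hom(\calV,\calV')$ with $\beta'_\nu(Tu)=Q\beta_\nu(u)$. Translating by $h\in\Gamma$, we get
\begin{equation}\label{eq:pointwise}
\beta'_{h\nu}(Tu)=Q_h\,\beta_{h\nu}(u),\qquad u\in\calH,\quad Q_h:=h\cdot Q.
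\end{equation}

\smallskip\emph{Step 2: the Knapp--Stein kernel.} Let $k\in K$ and $g\in G$ with $gx_+\neq kx_+$. Write $k^{-1}g=\overline nw_0ma_\tau\overline n'$ according to the Bruhat decomposition, and put
\[
\calK(g,k)=e^{-\lambda\tau}\xi(m)^{-1}\Theta^{-1}\in GL(J_0).
\]
For $w\in J_0$ we have, locally uniformly in $(g,k)$,
\[
e^{\lambda t}\beta(\pi(ka_t)\widetilde w)(g)=e^{-\lambda\tau}\xi(m)^{-1}\beta(\widetilde w)(a_{-t}\overline na_tw_0)\longrightarrow\calK(g,k)w.
\]
Lift $\nu$ to $K$ by a measurable section, and let $\varphi\in L^2(\nu,\calV)$. The vectors
\[
u_t=\int e^{\lambda t}\pi(ka_t)\widetilde{\varphi(k)}\td\nu(k)
\]
are bounded in $\calH$ by Proposition~\ref{prop:trace}\,(i). By Lemma~\ref{lem:beta} they converge weakly to $\beta_\nu^*\varphi$. Since $\beta_{h\nu}$ is weakly continuous, we conclude that $h\nu$-almost everywhere outside $\supp\varphi$,
\[
\beta_{h\nu}(\beta_\nu^*\varphi)(g)=\int\calK(g,k)\varphi(k)\td\nu(k).
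\]

For bounded $\varphi$, Step 1 shows that $T\beta_\nu^*\varphi=(\beta'_\nu)^*(Q'^*\varphi)$. Insert $u=\beta_\nu^*\varphi$ into \eqref{eq:pointwise}, and let $\varphi$ run through a countable family of sections with small supports. The diagonal is a null set, so we obtain
\begin{equation}\label{eq:kernel}
Q_h(g)=\calK'(g,k)\,Q'(k)^*\,\calK(g,k)^{-1}
\end{equation}
for $(h\nu\otimes\nu)$-almost all $(gx_+,kx_+)$.

\smallskip\emph{Step 3: Zariski density.} For fixed $y=kx_+$, the right hand side of \eqref{eq:kernel} is a section $\Psi_y$ of $\Hom(\calV,\calV')$ over $\partial X\setminus\{y\}$. It is invariant under the unipotent group $N_y=k\overline Nk^{-1}$. By Fubini's theorem we can choose $y_1\neq y_2$ such that
\[
\Psi_{y_1}=Q_h=\Psi_{y_2}\qquad h\nu\text{-almost everywhere, for all }h\in\Gamma.
\]
Thus $\Psi_{y_1}$ and $\Psi_{y_2}$ agree on the Zariski dense set $\Gamma\supp\nu\setminus\{y_1,y_2\}$.

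We claim that they agree on $\partial X\setminus\{y_1,y_2\}$. In the chart and trivialization given by $N_{y_1}$, the first section is constant. The second has the form $n\mapsto\xi'(m(n))^{-1}Z\,\xi(m(n))$, where $Z$ is constant and $m(n)\in M\cap G_1$ is a Bruhat component. The map $m$ is real analytic and semialgebraic, and representations of the compact group $M\cap G_1$ are polynomial. So the difference of the two sections is real analytic and semialgebraic. If $\dim X\geq3$, its domain is connected. Unless the difference vanishes, its zero set is then a semialgebraic set of smaller dimension, which is not Zariski dense. If $\dim X=2$, then $\xi$ and $\xi'$ are trivial on $M\cap G_1$, because the non-tempered irreducible unitary representations of $SL(2,\RR)$ are spherical. The difference is then constant. This proves the claim.

The two sections therefore glue to a continuous section $\Psi$ over $\partial X$. It is invariant under $N_{y_1}$ and $N_{y_2}$, which generate $G_1$. For $h\in\Gamma$, the $G_1$-invariant sections $h\cdot\Psi$ and $\Psi$ both equal $Q_h$ almost everywhere for $h\nu$, so they coincide. Since $G_1\Gamma$ is dense in $G$, the section $\Psi$ is $G$-invariant and comes from an element of $\Hom_M(J_0,J_0')$. By Fact~\ref{fact} and Schur's lemma, it is zero if $\pi\not\cong\pi'$ and a scalar $z$ if $\pi=\pi'$. Now \eqref{eq:pointwise} gives (ii) and (iii).
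\end{proof}

\subsection{The branching law}

\begin{thm}\label{thm:main}
Let $\Gamma\subseteq G$ be discrete and Zariski dense, and let $\pi$ be any irreducible unitary representation of $G$.
\begin{enumerate}
\item[(i)] If $\delta<2\lambda$, then $\pi|_\Gamma$ is subregular. If $\delta=2\lambda$, it is tempered.
\item[(ii)] If $\delta>2\lambda$, then $\pi|_\Gamma=\pi_\Gamma\oplus\pi_\reg$, with $\pi_\Gamma$ irreducible and not tempered and with $\pi_\reg$ subregular. This decomposition is unique, and the space of $\pi_\reg$ is $\calH_0(\nu)$.
\item[(iii)] If $\delta>2\lambda$ and $\delta>2\lambda'$, then $\pi_\Gamma\cong\pi'_\Gamma$ only if $\pi\cong\pi'$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) By Fact~\ref{fact}, the $K$-finite matrix coefficients lie in $\ell^2(\Gamma)$ in the first case, and in $\ell^{2+\epsilon}(\Gamma)$ for all $\epsilon>0$ in the second. The assertions follow from Godement's theorem \cite[\S13.8]{Dix} and from \cite[Theorem 1]{CHH}, respectively.

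(ii) Here $\lambda<\rho$, because $\delta\leq2\rho$. The space $\calH_0(\nu)$ is subregular by Theorem~\ref{thm:Hardy}. Its orthogonal complement $\calH_\Gamma$ is non-zero, since $\beta(V)$ spans every fibre of $\calV$. Let $T$ commute with $\pi(\Gamma)$. By Proposition~\ref{prop:intertwiner}\,(iii), the operator $T^*$ acts on $\calH_\Gamma$ by the scalar $\overline z$. Hence $\calH_\Gamma$ is irreducible.

To see that it is not tempered, choose $f$ and $u,v\in V$ for which the limit in Lemma~\ref{lem:limit} is non-zero. Put
\[
q_m(\gamma)=p_m(\gamma)f(k_\gamma,l_\gamma)e^{\lambda|\gamma|}.
\]
Then $\liminf\|\pi(q_m)\|>0$. It suffices to show that the norm of convolution by $q_m$ on $\ell^2(\Gamma)$ tends to zero. We argue as in the proof of Haagerup's inequality \cite{Haa}. Split the matrix entries, indexed by pairs $(\gamma x,x)$, according to the integer parts $r$ of $|\gamma|$ and $j\leq r$ of $(\gamma^{-1}o|xo)$. Observe that
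\[
(\gamma^{-1}o\,|\,xo)+(\gamma o\,|\,\gamma xo)=|\gamma|.
\]
By the Frostman property of $\check p_m$ and $p_m$, the $(r,j)$-piece has absolute column sums at most $Ce^{\lambda r-dj}$ and absolute row sums at most $Ce^{\lambda r-d(r-j)}$. By the Schur test its norm is at most $Ce^{-\eta r}$. The total norm is at most $C\sum_{r\geq m(R-c)-1}(r+1)e^{-\eta r}$, which tends to zero.

It follows that $\calH_0(\nu)$ is the largest tempered subrepresentation of $\pi|_\Gamma$. This gives uniqueness. In particular, $\calH_0(\nu)$ does not depend on the choice of the $p_m$.

(iii) Choose $d>2\max(\lambda,\lambda')$ and assume that $\lambda\leq\lambda'$. Extend an equivalence $\calH_\Gamma\to\calH'_\Gamma$ by zero to a map $T:\calH\to\calH'$. If $\pi\not\cong\pi'$, this contradicts part (i) or part (ii) of Proposition~\ref{prop:intertwiner}.
\end{proof}

\subsection{The subregular part}

Let $\Lambda\subseteq\partial X$ be the limit set of $\Gamma$. The conical limit set $\Lambda_c$ consists of the points $x$ such that the ray $[o,x)$ comes within bounded distance of infinitely many points of $\Gamma o$.

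\begin{prop}\label{prop:conical}
In the situation of Theorem~\ref{thm:main}\,(ii), a vector $u$ belongs to $\pi_\reg$ if and only if $\beta_\mu(u)=0$ for every Frostman measure $\mu$ of exponent greater than $2\lambda$ carried by $\Lambda_c$. In particular, if $\Lambda_c$ has full Lebesgue measure, then every non-tempered irreducible unitary representation of $G$ stays irreducible on $\Gamma$.
\end{prop}

\begin{proof}
The segments $[o,\gamma o]$, $\gamma\in\Sigma^m$, stay within a fixed distance of $\Gamma o$. So $\nu$ and its $\Gamma$-translates are carried by $\Lambda_c$, and the condition is sufficient.

Conversely, let $u\in\calH_0(\nu)$. Fix a ball $B\subseteq N$ and $r>0$. Let $B_\gamma$ be the set of $n\in B$ such that $d(na_to,\gamma o)\leq r$ for some $t\geq0$. Then $\mu(B_\gamma)\leq Ce^{-2\lambda|\gamma|}$. For such $n$ and $t$ we have $t=|\gamma|+O(1)$, and \eqref{eq:almostflat} gives
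\[
|\Phi_u(na_t)|\leq Cb_\gamma,\qquad b_\gamma:=|\Phi_u(s_\gamma)|+e_u(s_\gamma).
\]
By \eqref{eq:Hardy}, the function $\sum_\gamma e^{2\lambda|\gamma|}b_\gamma^2\mathbf 1_{B_\gamma}$ is $\mu$-integrable. Hence, for $\mu$-almost every $n$ lying in infinitely many $B_\gamma$, the quantity $e^{\lambda t}\Phi_u(na_t)$ tends to zero along a sequence. By Proposition~\ref{prop:trace}\,(ii), $\beta_\mu(u)(n)=0$ at almost all such points. Letting $B$ and $r$ grow gives $\beta_\mu(u)=0$.

If $\Lambda_c$ has full measure, then $\delta=2\rho$ by the Borel--Cantelli lemma, and we may take for $\mu$ the Lebesgue measure. The kernel of $\beta_\mu$ is then a proper closed $G$-invariant subspace, so it is zero.
\end{proof}

We say that a non-tempered $\pi$ belongs to the \emph{complementary series} if $C^\infty(\partial X,\calV)$ is irreducible. In that case $\beta$ is onto, by the Casselman--Wallach theorem \cite[Chapter 11]{Wal}.

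\begin{prop}\label{prop:infinite}
Let $\pi$ belong to the complementary series. Let $\Gamma$ be any discrete subgroup which acts faithfully on $X$ and has $\Lambda\neq\partial X$. Then $\pi|_\Gamma$ contains $\infty\cdot\ell^2(\Gamma)$. Consequently, for such $\pi$ and $\Gamma$ the subregular representations in Theorem~\ref{thm:main} are equivalent to $\infty\cdot\ell^2(\Gamma)$.
\end{prop}

\begin{proof}
Choose a non-empty open set $O\subseteq\partial X$ which is disjoint from all its non-trivial $\Gamma$-translates. Choose $u_j\in\calH^\infty$, $j\in\NN$, whose boundary values have disjoint supports in $O$ and norm one in $L^2(\mu,\calV)$, where $\mu$ is the Lebesgue measure. Consider the map
\[
u\longmapsto\big(\ip{\beta_\mu(\pi(\gamma)^{-1}u)}{\beta(u_j)}\big)_{(\gamma,j)\in\Gamma\times\NN}
\]
on the space of those $u$ for which the right hand side is square summable. It is closed and $\Gamma$-equivariant, and it sends the vectors $\pi(\gamma)u_j$ to the standard basis. Its polar decomposition, taken on the closure of its domain, embeds $\infty\cdot\ell^2(\Gamma)$ into $\calH$. This copy is tempered, so it lies in the subregular part. Finally, two unitary representations each of which is contained in the other are equivalent.
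\end{proof}

\section{Rigidity}\label{sec:rigid}

\begin{thm}\label{thm:rigid}
Let $G$ and $G'$ be connected simple Lie groups of real rank one with trivial center. Let $\iota:\Gamma\to\Gamma'$ be an isomorphism between Zariski dense discrete subgroups. Let $\pi$ and $\pi'$ be non-trivial irreducible unitary representations of $G$ and $G'$ with $2\lambda<\delta$ and $2\lambda'<\delta'$. If $\pi_\Gamma\cong\pi'_{\Gamma'}\circ\iota$, then $\iota$ extends to an isomorphism $G\to G'$, and $\pi\cong\pi'\circ\iota$.
\end{thm}

\begin{proof}
Identify $\Gamma$ with $\Gamma'$, and extend the given equivalence by zero to $T:\calH\to\calH'$. We have $\lambda,\lambda'>0$, since the matrix coefficients of $\pi$ and $\pi'$ vanish at infinity.

\smallskip\emph{Step 1.} We claim that there is $c_1$ such that every set $\calA$ of type $(R,R')$ satisfies
\begin{equation}\label{eq:compare}
\log\#\calA\geq2\lambda R+c_1\quad\Longrightarrow\quad\lambda'R'\leq\lambda R+c_1.
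\end{equation}
Take $\Sigma$ and $p_m$ from Lemma~\ref{lem:semigroup}, with Frostman exponents $d$ in $G$ and $d'$ in $G'$. If $c_1$ is large, then
\begin{equation}\label{eq:entropy}
\log\#\Sigma>2\lambda(R+c)+4c\rho',
\end{equation}
and in particular $d>2\lambda$. Since $T^*\calH'=\calH_\Gamma$ is not contained in $\calH_0(\nu)$, there is $u'\in V'$ with $\beta_\nu(T^*u')\neq0$. By Lemma~\ref{lem:limit} there are $v\in V$ and $\epsilon>0$ such that, for infinitely many $m$,
\[
\sum_\gamma p_m(\gamma)|\ip{\pi(\gamma)v}{T^*u'}|\geq\epsilon\,e^{-\lambda m(R+c)}.
\]
The left hand side equals $\sum_\gamma\check p_m(\gamma)|\ip{\pi'(\gamma)u'}{Tv}|$. By Proposition~\ref{prop:trace}\,(i) for $\pi'$, it is at most $Ce^{-\kappa m(R'-c)}$ for every $0\leq\kappa<\min(\lambda',d'/2)$. Hence
\[
\min(\lambda',d'/2)\,(R'-c)\leq\lambda(R+c).
\]
The limit measure on $\partial X'$ is $d'$-Frostman, so $d'\leq2\rho'$. By \eqref{eq:entropy},
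\[
\tfrac12d'(R'-c)=\tfrac12\log\#\Sigma-cd'>\lambda(R+c).
\]
So the minimum equals $\lambda'$, and \eqref{eq:compare} follows.

After enlarging $c_1$, we may assume that \eqref{eq:compare} also holds with $G$ and $G'$ exchanged. Applying both versions in turn, we find
\begin{equation}\label{eq:compare2}
\log\#\calA-2\lambda R\geq3c_1\quad\Longrightarrow\quad|\lambda R-\lambda'R'|\leq c_1.
\end{equation}

\smallskip\emph{Step 2.} There are sets $\calA$ for which $\log\#\calA-2\lambda R$ is arbitrarily large. Indeed, apply Lemma~\ref{lem:semigroup} to $G$ alone to get a set $\Sigma$ with $d>2\lambda$. Both lengths are $O(m)$ on $\Sigma^m$, so $\Sigma^m$ splits into $O(m^2)$ sets of fixed type. Take the largest one.

Let $h\in\Gamma$. By Lemma~\ref{lem:semigroup}\,(i), there is $f\in F$ such that a fixed proportion of $\calA fh$ forms a set of type $(R+|h|+O(1),\,R'+|h|'+O(1))$. If $\calA$ is chosen with $\log\#\calA-2\lambda R$ large compared with $|h|$, then \eqref{eq:compare2} applies to both sets. Subtracting, we see that $\lambda|h|-\lambda'|h|'$ is bounded on $\Gamma$. Passing to powers of $h$, we conclude that the translation lengths satisfy $\lambda\ell(h)=\lambda'\ell'(h)$ for all $h\in\Gamma$.

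\smallskip\emph{Step 3.} We finish as in \cite{DK}. By Benoist's theorem \cite{Ben}, the Jordan projections of a Zariski dense subgroup of a semisimple group generate a closed cone with non-empty interior. By Step 2, the graph of $\iota$ is therefore not Zariski dense in $G\times G'$. The Lie algebra of its Zariski closure is a proper subalgebra of $\frakg\oplus\frakg'$ which projects onto both simple factors. Hence it is the graph of an isomorphism $\frakg\to\frakg'$, and this isomorphism intertwines $\Ad\gamma$ with $\Ad\iota(\gamma)$. As the centers are trivial, it integrates to an isomorphism $G\to G'$ extending $\iota$. The last assertion is now Theorem~\ref{thm:main}\,(iii).
\end{proof}

\section{Subgroups of $SO_0(1,n+1)$ which are not Zariski dense}\label{sec:nondense}

Let $\pi^{(n)}_\sigma$, $0<\sigma<n$, be the spherical complementary series of $SO_0(1,n+1)$. Let $\mathcal Y^k$ be the space of harmonic polynomials of degree $k$ on $\RR^{n-m}$. For $0<m<n$, the theorem of M\"ollers and Oshima \cite{MO} gives the following decomposition under $SO_0(1,m+1)\times SO(n-m)$:
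\begin{equation}\label{eq:MO}
\pi^{(n)}_\sigma\cong(\text{tempered})\ \oplus\bigoplus_{\substack{k,j\in\NN\\ n-\sigma+2k+4j<m}}\pi^{(m)}_{\sigma-n+m-2k-4j}\boxtimes\mathcal Y^k.
\end{equation}

A non-elementary discrete subgroup which is not Zariski dense preserves the totally geodesic subspace spanned by its limit set. After conjugation and passage to a subgroup of index at most two, it is therefore of the form considered in the next theorem.

\begin{thm}
Let $0<m<n$, and let $\Gamma\subseteq SO_0(1,m+1)\times SO(n-m)$ be a discrete subgroup with Zariski dense projection to the first factor. Assume that $\delta<m$ and $\delta\notin n-\sigma+2\NN$. Then
\[
\pi^{(n)}_\sigma\big|_\Gamma\cong\infty\cdot\ell^2(\Gamma)\ \oplus\bigoplus_{\substack{k,j\in\NN\\ n-\sigma+2k+4j<\delta}}\big(\pi^{(m)}_{\sigma-n+m-2k-4j}\big)_\Gamma\otimes\mathcal Y^k.
\]
For every irreducible constituent $\vartheta$ of $\mathcal Y^k|_\Gamma$, the representation $(\pi^{(m)}_\tau)_\Gamma\otimes\vartheta$ occurring here is irreducible, and it determines $\tau$ and $\vartheta$.
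\end{thm}

\begin{proof}
Let $U$ be the closure of the projection of $\Gamma$ to $SO(n-m)$. Then $\Gamma$ is Zariski dense in $G=SO_0(1,m+1)\times U$. The $K$-finite matrix coefficients of the tempered part of \eqref{eq:MO} are $O((1+|g|)e^{-m|g|/2})$ by \cite[Theorem 2]{CHH}. Since $\delta<m$, this part is subregular on $\Gamma$.

The summand with indices $k,j$ has $2\lambda=n-\sigma+2k+4j$. Apply Theorem~\ref{thm:main} to its irreducible constituents $\pi^{(m)}_\tau\boxtimes\vartheta$. The space $\calH_0(\nu)$ for such a constituent is the tensor product of the corresponding space for $\pi^{(m)}_\tau$ with $\vartheta$. So its irreducible summand, which is present exactly when $2\lambda<\delta$, is $(\pi^{(m)}_\tau)_\Gamma\otimes\vartheta$. Finally, the limit set of $\Gamma$ lies in $S^m\neq S^n$. Proposition~\ref{prop:infinite}, applied to $\pi^{(n)}_\sigma$, shows that the subregular parts add up to $\infty\cdot\ell^2(\Gamma)$.
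\end{proof}

\end{document}
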